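\documentclass[11pt,twoside,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bd}{\bar d}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Exponential mixing and the Poisson Limit Theorem]{Exponential mixing and the Poisson Limit Theorem for skew products}
\author{Claude}
\date{Autonomous unpublished manuscript}

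\begin{abstract}
We characterise the points at which a skew product with exponentially mixing $C^{1+\alpha}$ fibre diffeomorphisms satisfies the Poisson Limit Theorem. Only two-point correlations are assumed to decay, and the base is an arbitrary ergodic map. In particular, every exponentially mixing $C^{1+\alpha}$ diffeomorphism preserving a smooth measure satisfies the Poisson Limit Theorem almost everywhere.

For bases with polynomial deviation bounds we lower the fibre dimension required in a theorem of Auer. The new bounds are optimal when the deviation exponent is at least $\frac12$. Over toral translations we find the exact Diophantine condition.
\end{abstract}
\maketitle

\part{Results}
\section{Introduction}

The visits of a chaotic system to a small ball are expected to form a Poisson process. This statement is called the Poisson Limit Theorem (PLT). For invertible smooth maps it has been proved along two lines. The first uses a given hyperbolic structure, such as partial hyperbolicity \cite{D}, a Young tower \cite{CC,PS}, or contraction and distortion estimates \cite{HY}. The second assumes quantitative mixing of all orders, see \cite{DFL} and, for random maps, \cite{A2}. Exponential mixing of order two is known to imply the Bernoulli property \cite{DKRH} (see \cite{M} for SRB measures). Whether it implies exponential mixing of all orders is asked in \cite{DKRH}, and to our knowledge this is open.

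Auer \cite{A} showed that the PLT can hold without weak mixing. He considers skew products whose fibre, of dimension $d$, is exponentially mixing of all orders. The base has dimension $d'$, and ergodic sums of $C^s$ functions on it deviate from their mean by $O(N^\delta)$ in $L^2$. His main result \cite[Theorem 5]{A} gives the PLT at slowly recurrent points if
\begin{equation}\label{old}
(1-\delta)\,d>3d'(s+1).
\end{equation}
Some restriction is to be expected: by \cite{GRS}, the exponential law can fail for torus extensions built from well approximable translations.

We strengthen Auer's theorem in three ways. For fibre diffeomorphisms, mixing of order two is enough. We give a condition that is necessary and sufficient, at every point. Finally, \eqref{old} can be replaced by
\[
(1-\delta)(d+d')>s+d',
\]
and by $(1-\delta)(d+d')>s+d'/2$ at almost every point. For $\delta\ge\frac12$ neither inequality can be weakened. The first improvement appears to be new even when the base is a single point.

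\section{Preliminaries}

Let $X$ be a closed Riemannian manifold of dimension $d\ge1$, and let $Y$ be a Riemannian manifold without boundary of dimension $d'\ge0$. They carry probability measures $\mu$ and $\nu$ with positive continuous densities. Let $R:Y\to Y$ be a measurable, ergodic, $\nu$-preserving map. Let $(T_y)_{y\in Y}$ be a measurable family of $\mu$-preserving maps of $X$. We put
\[
S(x,y)=(T_yx,Ry),\qquad T^n_y=T_{R^{n-1}y}\circ\dots\circ T_y,\qquad \PP=\mu\times\nu,\qquad \bd=d+d'.
\]
A set in the subscript of a measure denotes conditioning.

Fix $(x^*,y^*)\in X\times Y$, and let $Q_r$ be the ball of radius $r$ around it in the product Riemannian metric. Write
\[
m_r=\PP(Q_r)\asymp r^{\bd},\qquad f_r(y)=\mu(x\;|\;(x,y)\in Q_r).
\]
Let $\varphi_{Q_r}$ be the first time $n\ge1$ at which an orbit lies in $Q_r$. Let $\Phi_{Q_r}$ be the sequence consisting of $\varphi_{Q_r}$ and the gaps between the later visits.

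\begin{definition}
$S$ satisfies the PLT at $(x^*,y^*)$ if, as $r\to0$, the law of $m_r\Phi_{Q_r}$ under $\PP$ converges to that of an iid sequence of standard exponential variables.
\end{definition}

Equivalently, the visiting times multiplied by $m_r$ converge to a Poisson process of rate one. Their intensity always converges to Lebesgue measure. So by Kallenberg's criterion \cite[Theorem 4.7]{K}, the PLT holds as soon as
\begin{equation}\label{kall}
\PP\bigl(S^n(x,y)\notin Q_r\text{ for all $n$ with }nm_r\in I\bigr)\to e^{-|I|}
\end{equation}
for every finite union $I$ of bounded intervals in $(0,\infty)$.

\section{The criterion for skew products}

The first three conditions concern the system.\footnote{In \cite{A} the mixing constants may depend on $y$. The set of $y$ for which given constants work at all times is forward invariant, so by ergodicity this is no more general. The exponent $s$ is called $r'$ there.}

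\begin{itemize}
\item[(EM)] The maps $T_y$ are diffeomorphisms, and $T_y^{\pm1}$ are bounded in $C^{1+\alpha}$ uniformly in $y$, for some $\alpha\in(0,1]$. There are $C,\gamma,k>0$ such that, for a.e.\ $y$ and all $n\ge1$,
\[
\Bigl|\int\phi\cdot\psi\circ T_y^n\dd\mu-\int\phi\dd\mu\int\psi\dd\mu\Bigr|\le Ce^{-\gamma n}\|\phi\|_{C^k}\|\psi\|_{C^k}.
\]
\item[(MEM)] For each $q\ge2$ there are $C,\gamma,k>0$ such that, for a.e.\ $y$ and all $0\le n_1<\dots<n_q$,
\[
\Bigl|\int\prod_i\phi_i\circ T_y^{n_i}\dd\mu-\prod_i\int\phi_i\dd\mu\Bigr|\le Ce^{-\gamma\min_i(n_{i+1}-n_i)}\prod_i\|\phi_i\|_{C^k}.
\]
\item[(EE)] There are $C,s>0$ and $0\le\delta<1$ such that, for all $N\ge1$,
\[
\Bigl\|\sum_{n=1}^{N}f\circ R^n-N\int f\dd\nu\Bigr\|_{L^2(\nu)}\le CN^\delta\|f\|_{C^s}.
\]
\end{itemize}
The other three concern the point $(x^*,y^*)$.
\begin{itemize}
\item[(NS)] For every $K>0$ we have $\PP_{Q_r}(\varphi_{Q_r}\le K|\log r|)\to0$ as $r\to0$.
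\item[(LR)] There is $c>0$ such that $\varphi_{Q_r}\ge c|\log r|$ a.e.\ on $Q_r$, for small $r$.
\item[(LLN)] For every $t>0$ we have $\sum_{1\le n\le t/m_r}f_r\circ R^n\to t$ in $\nu$-probability as $r\to0$.
\end{itemize}
Thus (NS) excludes short returns, and (LLN) is a weak law of large numbers in the base. The sums in (LLN) are nonnegative and their means tend to $t$, so the convergence then also holds in $L^1$.

\begin{theorem}\label{main}
Assume (EM). Then $S$ satisfies the PLT at $(x^*,y^*)$ if and only if (NS) and (LLN) hold at this point. Condition (NS) holds at almost every point.
\end{theorem}

If $Y$ is a point, (LLN) is trivial.

\begin{corollary}\label{single}
Let $T$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold that is exponentially mixing for a measure with positive continuous density. Then $T$ satisfies the PLT exactly at the points where (NS) holds. In particular it satisfies the PLT almost everywhere.
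\end{corollary}

\begin{theorem}\label{dim}
Assume (EE).
\begin{enumerate}[(i)]
\item If $(1-\delta)(d+d')>s+d'$, then (LLN) holds at every point.
\item If $(1-\delta)(d+d')>s+d'/2$, then (LLN) holds for a.e.\ $y^*$ and every $x^*$.
\end{enumerate}
Hence, under (EM), the PLT holds at every point satisfying (NS) in case (i), and almost everywhere in case (ii).
\end{theorem}

The fibre maps in \cite{A} need not be smooth or invertible. The next statement shows that the new dimension bounds apply in that setting as well.

\begin{proposition}\label{mem}
Assume (MEM). If (NS), (LR) and (LLN) hold at $(x^*,y^*)$, then so does the PLT.
\end{proposition}

\begin{theorem}\label{sharp}
Let $d,d'\ge1$, $s>0$ and $\frac12\le\delta<1$, and let $Y=\T^{d'}$ with Lebesgue measure.
\begin{enumerate}[(i)]
\item If $(1-\delta)(d+d')\le s+d'$, there are a measurable map $R$ satisfying (EE) with these exponents and a point $y^*$ such that (LLN) fails at $(x^*,y^*)$ for every $x^*$.
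\item If $(1-\delta)(d+d')\le s+d'/2$, then $R$ can be chosen so that this happens for a.e.\ $y^*$.
\end{enumerate}
The PLT fails at these points for every skew product over $R$ that satisfies (EM).
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item For $d'\ge1$, the inequality in Theorem \ref{dim}(i) is weaker than \eqref{old}. It is also weaker than the bound $(1-\delta)d>d'(s+1)$, obtained in \cite[Remark 8]{A} from a pointwise version of (EE).
\item The recurrence hypothesis (BR) of \cite{A} implies (NS) and (LR), provided its fibrewise conditions are uniform in $y$. This is automatic for direct products. Both conditions also hold if the minimal return time of $R$ to $B_r(y^*)$ grows faster than $|\log r|$.
\item We do not know whether Theorem \ref{dim} is optimal for $\delta<\frac12$, or within the class of smooth $R$. Our method gives no rate of convergence, and it does not decide whether (EM) implies (MEM).
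\end{enumerate}
\end{remark}

\section{Examples}

In this section $S$ is any skew product satisfying (EM) over the given base. The verifications are in \S\ref{exproofs}. We write $\|\cdot\|_\T$ for the distance to the nearest integer.

\begin{example}\label{rot}
Let $R$ be an ergodic translation of the flat torus $\T^{d'}$ by $\omega$. If
\begin{equation}\label{dioph}
|k|^{d+d'}\,\|k\cdot\omega\|_\T\to\infty\qquad\text{as }|k|\to\infty,\ k\in\mathbb Z^{d'},
\end{equation}
then $S$ satisfies the PLT everywhere. Otherwise it satisfies the PLT nowhere.
\end{example}

Almost every $\omega$ satisfies \eqref{dioph}, whatever the value of $d$. If $\|k\cdot\omega\|_\T\ge c|k|^{-n}$, it suffices that $d>n-d'$, whereas \cite{A} asks for $d>3d'(n+1)$.

\begin{example}\label{horo}
Let $R$ be the time one map of the horocycle flow of a compact hyperbolic surface whose Laplacian has no eigenvalue in $(0,\frac14)$. Then $S$ satisfies the PLT everywhere, for every $d\ge2$.
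\end{example}

For an arbitrary compact hyperbolic surface, one can insert the exponents $s=15$ and $\delta=\frac56+\eps$ from \cite{A} into Theorem \ref{dim}(i). This gives $d>105$ in place of $d>288$.

\section{The coupling theorem}

The main step is to show that a small ball is forgotten for all future times. We may replace $R$ by its natural extension, since this does not affect forward orbits. In the next theorem $(Y,\nu)$ is only used as a standard probability space.

\begin{theorem}\label{coupling}
Assume (EM), and let $R$ be invertible. There are $K,\rho>1$ and $J\in\mathbb N$ such that, for each $\eps>0$, there are $r_\eps>0$ and $Y_\eps\subset Y$ with $\nu(Y_\eps)\ge1-\eps$ for which the following holds for a.e.\ $y$.

Let $B\subset X$ be any ball of radius $r<r_\eps$, and let $M\ge K|\log r|$. Suppose that the orbit of $y$ visits $Y_\eps$ during each of the time windows
\begin{equation}\label{windows}
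[\rho^{-2j-1}M,\;\rho^{-2j}M],\qquad 0\le j\le J.
\end{equation}
Then, for all Borel sets $E\subset X$ and all $N\ge M$,
\[
\mu_B\bigl(x\;\big|\;\exists x'\in E:\ \dist(T^n_yx,T^n_yx')<r^2\text{ for }M\le n\le N\bigr)\ge\mu(E)-\eps .
\]
\end{theorem}

For a single diffeomorphism the condition on $y$ is void. The estimate is then uniform in the centre of $B$, which need not be Lyapunov regular.

We borrow from \cite{DKRH} the idea that mixing at exponentially small scales beats the subexponential growth along zero Lyapunov exponents. There it leads to a matching of typical unstable leaves for most times. Here the initial set is an arbitrary ball, and the matching must hold at all times.

\part{Proofs}

By mollification, (EM) also holds with Lipschitz norms in place of $C^k$ norms, for a smaller $\gamma$. We fix this $\gamma$ and put $\theta=\gamma/(2d+3)$. We also fix $\chi\ge\theta$ with $\|DT_y^{\pm1}\|\le e^\chi$.

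\section{Coupling}
\subsection{The strategy}

We cut most of the image of $B$ at a suitable time into thin strips that cross small boxes in the non-contracting directions. We cover most of the image of $E$ by strips that cross the same boxes in the contracting directions. Inside one box, two such strips are almost independent. By (EM), each box receives the right share of $B$.

\subsection{Lyapunov frames}

A \emph{frame} at $x$ is a linear isomorphism $\R^d\to T_xX$. Frames at nearby points are compared by parallel transport.

By (EM) and the ergodicity of $R$, the map $S$ is ergodic. We use the Oseledets--Pesin reduction theorem together with the tempering lemma \cite[\S S.2]{KM}, in the following form. There are $\lambda>0$ and a splitting $\R^d=\R^{d_1}\times\R^{d_2}$ such that, for each $\tau\in(0,\lambda)$, there are measurable frames $L(z)$ at $x$, where $z=(x,y)$, and a measurable function $\ell\ge1$ satisfying, almost everywhere,
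\[
\|L(z)^{\pm1}\|\le\ell(z),\qquad \ell(Sz)\le e^\tau\ell(z),\qquad L(Sz)^{-1}\,D_xT_y\,L(z)=\diag(A,G),
\]
where the blocks $A,G$ depend on $z$ and
\begin{equation}\label{standard}
\|A\|\le e^{-\lambda},\qquad\|G^{-1}\|\le e^\tau,\qquad\|G\|\le e^{\chi+\lambda}.
\end{equation}
Here $d_1$ is the number of negative exponents. The argument below allows either factor to be trivial. We call a matrix $\diag(A,G)$ with \eqref{standard} \emph{standard}.

We choose
\[
\kappa=\min\Bigl(\frac\theta4,\frac\lambda2\Bigr),\quad \tau=\frac{\alpha\kappa}4,\quad \rho^3=1+\frac{\theta}{2\chi},\quad \rho^{2J-1}\ge\frac{8\chi}\theta,\quad K=\frac{3\rho^{2J+1}}{\theta}.
\]
Now fix a small $\eps>0$. Give $Y$ a compact metric topology. By Lusin's theorem there is a compact set $P\subset X\times Y$ with $\PP(P)>1-\eps^2$, on which $L$ is continuous and $\ell\le\ell_0$ for some $\ell_0$. We may assume that the properties above hold along the orbit of every point of $P$. Put
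\[
P_y=\{x\;|\;(x,y)\in P\},\qquad Y_\eps=\{y\;|\;\mu(P_y)>1-\eps\}.
\]
Then $\nu(Y_\eps)\ge1-\eps$. In this section, constants $C$ may depend on $\eps$ and $\ell_0$, while those in $O(\eps)$ depend only on $J$.

\subsection{Strips}

The first lemma is a version of Shilnikov's classical boundary value problem, with summable errors.

\begin{lemma}\label{bvp}
Let $F_0,\dots,F_{n-1}:\R^d\to\R^d$ be $C^1$ maps fixing $0$. Suppose that $\sup\|DF_k-\diag(A_k,G_k)\|\le\eta_k$ for standard matrices, where $\sum\eta_k\le\eta$ and $\eta$ is small.

Then for each $(a,b)\in\R^{d_1}\times\R^{d_2}$ there is a unique orbit $v_{k+1}=F_k(v_k)$, $v_k=(a_k,b_k)$, with $a_0=a$ and $b_n=b$. It is $C^1$ in $(a,b)$, and
\begin{gather}
\|\partial_av_k\|\le2e^{-\lambda k},\qquad\|\partial_bv_k\|\le2e^{\tau(n-k)},\qquad\|\partial_ab_0\|+\|\partial_ba_n\|=O(\eta),\label{der}\\
|\det\partial_bb_0|=e^{O(\eta)}\prod_k|\det G_k|^{-1}.\label{det}
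\end{gather}
The implied constants, and how small $\eta$ must be, depend only on $d$ and $\lambda$.
\end{lemma}

\begin{proof}
(i) Write $F_k=\diag(A_k,G_k)+(F_k^1,F_k^2)$. The problem is equivalent to the fixed point equation
\begin{align*}
a_k&=A_{k-1}\cdots A_0\,a+\sum_{j<k}A_{k-1}\cdots A_{j+1}F^1_j(v_j),\\
b_k&=G_k^{-1}\cdots G_{n-1}^{-1}\,b-\sum_{j\ge k}G_k^{-1}\cdots G_j^{-1}F_j^2(v_j).
\end{align*}
For $w\in\{\tau,\lambda\}$ consider the norm $\max_ke^{wk}|v_k|$. In either norm the sums define a map with Lipschitz constant at most $2e^\lambda\eta$. This gives existence, uniqueness and $C^1$ dependence.

Differentiating, $\partial_av$ differs from the derivative of the first terms by $O(\eta)$ in the norm with $w=\lambda$. Likewise $\partial_bv$ differs from the derivative of the first terms by $O(\eta)e^{\tau n}$ in the norm with $w=\tau$. This is \eqref{der}.

(ii) We have $\partial_ba_k=\Gamma_k\,\partial_bb_k$, where $\Gamma_0=0$ and, inductively,
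\[
\Gamma_{k+1}=(A_k\Gamma_k+O(\eta_k))(G_k+O(\eta_k))^{-1},\qquad \|\Gamma_{k+1}\|\le e^{\tau-\lambda}+O(\eta_k)\le1.
\]
Thus $\partial_bb_{k+1}=(G_k+O(\eta_k))\,\partial_bb_k$. Since $\partial_bb_n$ is the identity and $\|G_k^{-1}\|\le e^\tau$, \eqref{det} follows.
\end{proof}

A \emph{box of side $\sigma$} is a set $\Delta=\Psi(\Delta_1\times\Delta_2)$. Here $\Psi=\exp_w\circ L$ for a frame $L$ at $w$ with $\|L^{\pm1}\|\le\ell_0$, and $\Delta_i\subset\R^{d_i}$ are open cubes of side $\sigma$ in a fixed small neighbourhood of $0$. The chart $\Psi$ is part of the data. The \emph{core} of $\Delta$ is obtained by removing a margin of width $\eps\sigma/(4d)$. For small $\sigma$ it has measure at least $(1-\eps)\mu(\Delta)$.

\begin{definition}
Let $\Delta,\Delta'$ be boxes of sides $\sigma$ and $\sigma'=\sigma e^{-\kappa n}$. An orbit segment $x_k=T^k_yx_0$, $0\le k\le n$, \emph{$\eta$-joins} $\Delta$ to $\Delta'$ if $x_0$ and $x_n$ lie in the respective cores, and there are frames $L_k$ at $x_k$ such that
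\begin{itemize}
\item $\|L_k^{\pm1}\|\le2\ell_0e^{\tau k}$,
\item $L_0$ and $L_n$ are the derivatives of the charts of $\Delta$ and $\Delta'$ at these points,
\item the distances from $L_{k+1}^{-1}\,D_{x_k}T_{R^ky}\,L_k$ to the set of standard matrices add up to at most $\eta$.
\end{itemize}
The connected component of $\Delta\cap(T^n_y)^{-1}\Delta'$ containing $x_0$ is then called a \emph{strip} from $\Delta$ to $\Delta'$.
\end{definition}

\begin{lemma}\label{strips}
There is $\eta>0$ such that the following holds for strips with small $\sigma$ and large $n$, uniformly in $y$.
\begin{enumerate}[(a)]
\item Every $x$ in the strip satisfies $\dist(T^k_yx,x_k)\le C\sigma$ for $0\le k\le n$.
\item Let $V$ be a strip from $\Delta$ to $\Delta'$ starting over $y$, and let $V'$ be a strip from $\Delta'$ to $\Delta''$ starting over $R^ny$. Then
\[
\mu\bigl(V\cap(T_y^n)^{-1}V'\bigr)\ge(1-\eps)\frac{\mu(V)\mu(V')}{\mu(\Delta')}.
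\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use the charts $\exp_{x_k}\circ L_k$ for $0<k<n$. At the two ends use the charts of the boxes, translated so that $x_0$ and $x_n$ become the origin. Let $F_k$ be $T_{R^ky}$ read in these charts. On the ball of radius $8\sqrt d\,\sigma e^{-\kappa k}$ we have
\[
\|DF_k-DF_k(0)\|\le Ce^{3\tau k}(\sigma e^{-\kappa k})^\alpha .
\]
Since $3\tau<\alpha\kappa$, these bounds add up to at most $C\sigma^\alpha$. Multiply the nonlinear part of $F_k$ by a cutoff that is supported in this ball and equals $1$ on the ball of half the radius. For small $\sigma$, Lemma \ref{bvp} applies to the modified maps, with $2\eta$ in place of $\eta$.

(ii) Let $(a,b)$ lie in the closure of $\Delta_1\times\Delta_2'$. By \eqref{der},
\[
|v_k|\le2\sqrt d\,\bigl(\sigma e^{-\lambda k}+\sigma'e^{\tau(n-k)}\bigr)\le4\sqrt d\,\sigma e^{-\kappa k}.
\]
So $(v_k)$ is a true orbit, and it stays within distance $C\sigma$ of $(x_k)$ in $X$. Moreover
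\[
|b_0|\le\sigma\,O\bigl(\eta+e^{(\tau-\kappa)n}\bigr),\qquad|a_n|\le\sigma'\,O\bigl(\eta+e^{(\kappa-\lambda)n}\bigr).
\]
For small $\eta$ and large $n$, both are smaller than the margins of the cores. Hence $b_0\in\Delta_2$ and $a_n\in\Delta'_1$.

The map $(a,b)\mapsto(a,b_0(a,b))$ is injective, because $v_0$ determines the orbit. By \eqref{det} it is a diffeomorphism from $\Delta_1\times\Delta'_2$ onto an open connected subset of $\Delta\cap(T^n_y)^{-1}\Delta'$ that contains $x_0$. This subset is also relatively closed, since its boundary points have $a\in\partial\Delta_1$ or $b\in\partial\Delta'_2$. It is therefore the strip, and (a) follows.

(iii) Consider (b). For small $\sigma$ the density of $\mu$ is constant on each box up to a factor $e^{O(\eta)}$, so we may compute with Lebesgue measure $|\cdot|$ in the charts. By \eqref{det}, the parameters $(a,b)$ of a random point of $V$ are uniform on $\Delta_1\times\Delta'_2$ up to a factor $e^{O(\eta)}$.

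Fix $a$. The image of such a point in $\Delta'$ is $(g(b),b)$, where $g=a_n(a,\cdot)$ and $\|Dg\|=O(\eta)$. In the same chart,
\[
V'=\{(a',h(a',b'))\;|\;a'\in\Delta'_1,\ b'\in\Delta''_2\},
\]
with $\|\partial_{a'}h\|=O(\eta)$ and $|\det\partial_{b'}h|=e^{O(\eta)}\mathcal J$ for a constant $\mathcal J$. Thus $|V'|=e^{O(\eta)}\mathcal J|\Delta'_1||\Delta''_2|$.

For each $b'\in\Delta_2''$ the equation $b=h(g(b),b')$ has a unique solution $b\in\Delta'_2$, by the contraction principle. The map $b'\mapsto b$ is injective, and its derivative is $(\mathrm{Id}-\partial_{a'}h\,Dg)^{-1}\partial_{b'}h$. Hence
\[
\frac{|\{b\in\Delta_2'\;|\;(g(b),b)\in V'\}|}{|\Delta'_2|}=e^{O(\eta)}\frac{\mathcal J|\Delta''_2|}{|\Delta'_2|}=e^{O(\eta)}\frac{|V'|}{|\Delta'_1\times\Delta'_2|}.
\]
Integrating over $a$ and taking $\eta$ small proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{coupling}}

Fix $\eta$ as in Lemma \ref{strips}. We prove the estimate with $O(\eps)$ in place of $\eps$, which is enough. All terms $o(1)$ refer to $r\to0$ and are uniform in the other data.

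(i) \emph{Grids.} Partition $X$, up to a null set, into finitely many open sets $U_i$ of diameter less than $\zeta$ with null boundaries. Given $y'\in Y$, choose $w_i\in P_{y'}$ within distance $\zeta$ of $U_i$ and put $\Psi_i=\exp_{w_i}\circ L(w_i,y')$. If there is no such point, use an orthonormal frame at a point of $U_i$.

Let $\mathcal G(y',\sigma)$ consist of the boxes contained in some $U_i$ that are images under $\Psi_i$ of cells of the lattice $\sigma\mathbb Z^d$. These boxes are disjoint. Their closures cover all points at distance at least $C\sigma$ from $\bigcup\partial U_i$.

The frame $L$ is uniformly continuous on $P$. So if $x\in U_i$ is $\zeta$-close to $w\in P_{y'}$, then the derivative of $\Psi_i$ at $x$ is close to $L(w,y')$, uniformly as $\zeta\to0$. We fix $\zeta$ so small that exchanging these two frames, at either end of an orbit segment, changes the adjacent almost standard matrix by at most $\eta/4$.

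(ii) \emph{Mixing on small scales.} Choose one time in each window \eqref{windows} at which the orbit of $y$ is in $Y_\eps$. Call these times $t_0<\dots<t_J$, and put $y_j=R^{t_j}y$. Our constants give
\[
e^{-\theta t_0}\le r^3,\qquad t_{j+1}-t_j\le\frac{\theta t_j}{2\chi},\qquad \frac{8\chi}\theta t_0\le t_J\le M.
\]
Let $\mu_j$ be the image of $\mu_B$ under $T_y^{t_j}$. For $A\subset X$ let $A^{(j)}$ be its $e^{-\theta t_j}$-neighbourhood. We apply (EM) to two functions with Lipschitz norm $O(e^{\theta t_j})$. The first lies between the indicators of $B$ and of the concentric ball of radius $r-r^2$, and the second between $1_A$ and $1_{A^{(j)}}$. Since $\mu(B)\ge e^{-d\theta t_j}/C$, we get
\begin{equation}\label{small}
\mu_j(A^{(j)})\ge(1-Cr)\mu(A)-Ce^{-(d+1)\theta t_j}.
\end{equation}
Put
\[
\sigma_0=e^{-2\chi t_0},\quad\sigma_1=\sigma_0e^{-\kappa(t_J-t_0)},\quad\mathcal G_0=\mathcal G(y_0,\sigma_0),\quad\mathcal G_1=\mathcal G(y_J,\sigma_1).
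\]
Then $\sigma_1\ge e^{-\theta t_J/2}$. Applying \eqref{small} to a slightly shrunk core gives
\begin{equation}\label{share}
\mu_J(\text{core of }\Delta)\ge(1-2\eps)\mu(\Delta)\qquad\text{for all }\Delta\in\mathcal G_1.
\end{equation}

(iii) \emph{Most points of $B$ are good.} For $j<J$ let
\[
A_j=\{w\in P_{y_j}\;|\;T_{y_j}^{t_{j+1}-t_j}w\in P_{y_{j+1}}\},
\]
so that $\mu(A_j)\ge1-2\eps$. Write $x_n=T^n_yx$. Call $x\in B$ \emph{good} if
\begin{enumerate}[(A)]
\item $x_{t_j}\in A_j^{(j)}$ for all $j<J$,
\item $x_{t_0}$ lies in the core of a box of $\mathcal G_0$ that is contained in $T^{t_0}_yB$,
\item $x_{t_J}$ lies in the core of a box of $\mathcal G_1$.
\end{enumerate}
By \eqref{small} and \eqref{share}, (A) and (C) fail with $\mu_B$-probability $O(\eps)$.

For (B), apply \eqref{small} to a fixed compact set of measure greater than $1-\eps$ that avoids $\bigcup\partial U_i$. It shows that the boxes of $\mathcal G_0$ have total $\mu_0$-measure at least $1-2\eps$. Their preimages at time $0$ have diameter at most $C\sigma_0e^{\chi t_0}<r^2$. So those contained in $T_y^{t_0}B$ have total $\mu_0$-measure at least $1-3\eps$. On these boxes $\mu_0$ is a multiple of $\mu$, so their cores have total $\mu_0$-measure at least $1-4\eps$.

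Thus the good points have $\mu_B$-measure $1-O(\eps)$.

(iv) \emph{Good points lie in strips.} Let $x$ be good, and choose $w_j'\in A_j$ within distance $e^{-\theta t_j}$ of $x_{t_j}$. During $[t_j,t_{j+1}]$ the orbits of these two points stay $e^{-\theta t_j/2}$-close. Transport the frames $L$ from the orbit of $(w_j',y_j)$ to the orbit of $x$. The resulting matrices differ from standard ones by a total of at most
\[
Ct_j\,e^{2\tau t_j}e^{-\alpha\theta t_j/2}=o(1).
\]
At each time $t_j$ with $0<j<J$ we have obtained two frames. They come from two points of $P_{y_j}$ at distance $o(1)$, so they differ by $o(1)$, and we keep one of them. There are fewer than $J$ such times. At $t_0$ and $t_J$ we switch to the frames of the boxes.

The total error is at most $\eta/2+o(1)$, and the frame at time $t_0+k$ satisfies the bound $2\ell_0e^{\tau k}$. Hence the segment $x_{t_0},\dots,x_{t_J}$ $\eta$-joins the boxes in (B) and (C).

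For $\Delta\in\mathcal G_1$ let $\mathcal V_\Delta$ be the set of strips to $\Delta$ obtained in this way. They lie in $T^{t_0}_yB$. Being connected components, distinct strips are disjoint. So the numbers $u_\Delta=\sum_{V\in\mathcal V_\Delta}\mu(V)/\mu(B)$ satisfy
\begin{equation}\label{past}
u_\Delta\le\mu_J(\Delta),\qquad\sum_\Delta u_\Delta\ge1-O(\eps).
\end{equation}

(v) \emph{Strips that follow $E$.} For a.e.\ $y$ we can choose an arbitrarily large $n\ge N$ with $R^ny_J\in Y_\eps$. Let $\mathcal G_2=\mathcal G(R^ny_J,\sigma_1e^{-\kappa n})$. Consider the points $w\in T^{t_J}_yE$ such that
\begin{itemize}
\item $w$ lies in $P_{y_J}$ and in the core of a box of $\mathcal G_1$,
\item $T^n_{y_J}w$ lies in $P_{R^ny_J}$ and in the core of a box of $\mathcal G_2$.
\end{itemize}
They have measure at least $\mu(E)-O(\eps)$. The orbit of such a point $\eta$-joins these two boxes, as one sees by taking the frames $L$ and switching at the ends.

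Let $\mathcal V'_\Delta$ be the set of resulting strips from $\Delta\in\mathcal G_1$. They are disjoint, and $u'_\Delta=\sum_{V'\in\mathcal V'_\Delta}\mu(V')/\mu(\Delta)$ satisfies
\begin{equation}\label{future}
0\le u'_\Delta\le1,\qquad\sum_\Delta\mu(\Delta)u'_\Delta\ge\mu(E)-O(\eps).
\end{equation}

(vi) \emph{Conclusion.} We have $C\sigma_1<r^2$. So by Lemma \ref{strips}(a), any $x\in B$ with $x_{t_J}$ in one of the strips $V'$ belongs to the set in the theorem. By Lemma \ref{strips}(b), followed by \eqref{past}, \eqref{share} and \eqref{future}, the $\mu_B$-measure of this set is at least
\[
(1-\eps)\sum_\Delta u_\Delta u'_\Delta\ge\sum_\Delta\mu_J(\Delta)u'_\Delta-O(\eps)\ge\mu(E)-O(\eps).\qquad\qed
\]

\section{The PLT for balls}
\subsection{Approximation}

We assume $R$ invertible, fix $t>0$ and put $N=\lfloor t/m_r\rfloor$. For given $y$ and a set of times $\I$, let
\begin{gather*}
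H_n=\{x\;|\;S^n(x,y)\in Q_r\},\qquad p_n=\mu(H_n)=f_r(R^ny)=O(r^d),\\
Z(\I)=\sum_{n\in\I}1_{H_n},\qquad\Lambda(\I)=\sum_{n\in\I}p_n.
\end{gather*}
Define $H_n^\pm$ and $p_n^\pm$ in the same way from $Q_{r\pm r^2}$, and put
\[
e_r(y)=\sum_{n=1}^{2N}(p_n^+-p_n^-).
\]
Then $\int e_r\dd\nu=O(r)$. Composing $r^{-3}(\dist(x,x^*)^2+\dist(y,y^*)^2-r^2)$ with fixed cutoffs gives functions $\phi^\pm_y(x)$ with $\|\phi_y^\pm\|_{C^k}=O(r^{-3k})$ and
\[
1_{Q_{r-r^2}}\le\phi^-\le1_{Q_r}\le\phi^+\le1_{Q_{r+r^2}}.
\]
In this section $o(1)$ may denote a function of $y$ that tends to $0$ in probability.

\subsection{Sufficiency in Theorem \ref{main}}

We verify \eqref{kall} for $I\subset(0,t]$, by the usual comparison of hitting and return times (cf.\ \cite{HSV}). Put $\I=\{n\;|\;nm_r\in I\}$, and let $V_i$ be the set of $x$ that lie in no $H_n$ with $n\in\I$, $n>i$.

(i) For $i\in\I$ we have $\mu(V_{i-1})=\mu(V_i)-\mu(H_i\cap V_i)$. Therefore
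\begin{equation}\label{rec}
\Bigl|\mu(V_0)-\prod_{i\in\I}(1-p_i)\Bigr|\le\sum_{i\in\I}|\mu(H_i\cap V_i)-p_i\mu(V_i)|.
\end{equation}
By (LLN) the product equals $e^{-|I|}+o(1)$. Fix $0<h<t$ and $\eps>0$, and let $M=\lfloor h/m_r\rfloor$. The $i$th term on the right of \eqref{rec} is at most
\begin{equation}\label{three}
\mu\Bigl(H_i\cap\bigcup_{i<n\le i+M}H_n\Bigr)+p_i\sum_{i<n\le i+M}p_n+|\mu(H_i\cap V_{i+M})-p_i\mu(V_{i+M})|.
\end{equation}

(ii) By (EM) there is $K_0$ such that $\mu(H_i\cap H_n)\le p_i^+p_n^++r^{3\bd}$ whenever $n-i>K_0|\log r|$. By (NS), the returns with $n-i\le K_0|\log r|$ contribute $o(1)$ in total. By (LLN) and monotonicity, $\sum_{i<n\le i+M}p_n^+=h+o(1)$ uniformly in $i\le N$. So the first two terms of \eqref{three} add up to at most $2th+o(1)$.

(iii) Call $y'$ \emph{admissible} if the fibre of $Q_r$ over $y'$ is a ball of radius at least $r^2$, and the orbit of $y'$ visits $Y_\eps$ in every window \eqref{windows}.

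Suppose that $R^iy$ is admissible. We apply Theorem \ref{coupling} twice over $R^iy$, with this fibre as $B$. First let $E$ be the event of avoiding $Q_{r+r^2}$ at all times in $\I$ after $i+M$. Then let $E$ be the event of visiting $Q_{r-r^2}$ at one of those times. This gives
\[
\mu_{H_i}(V_{i+M})\ge\mu(V_{i+M})-e_r-\eps,\qquad\mu_{H_i}(V^c_{i+M})\ge\mu(V^c_{i+M})-e_r-\eps.
\]
So for these $i$ the last terms of \eqref{three} add up to at most $t\eps+o(1)$.

(iv) For the other $i$ we bound the last term by $p_i$. The expected sum is at most $N$ times the integral of $f_r$ over the inadmissible points. The fibres of radius less than $r^2$ contribute $o(m_r)$ to this integral.

Let $W$ be the set of integers in one window, so that $\#W\sim c/m_r$ for some $c>0$. The points that miss $Y_\eps$ throughout $W$ contribute at most
\[
\frac1{\#W}\sum_{n\in W}\int f_r\cdot1_{Y_\eps^c}\circ R^n\dd\nu=\int_{R^{-M}Y_\eps^c}\frac1{\#W}\sum_{n\in W}f_r\circ R^{M-n}\dd\nu\le m_r(\eps+o(1)),
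\]
by the $L^1$ form of (LLN).

The left side of \eqref{rec} is at most $1$. Collecting the estimates, its $\nu$-integral has upper limit at most $2th+(J+2)t\eps$. Letting $h,\eps\to0$ proves \eqref{kall}.\qed

\subsection{Necessity in Theorem \ref{main}}

Assume the PLT.

(i) Decomposing according to the last visit up to time $N$ gives
\[
\PP(\varphi_{Q_r}\le N)\le m_rK|\log r|+t\,\PP_{Q_r}(\varphi_{Q_r}>K|\log r|).
\]
The left side tends to $1-e^{-t}$. Dividing by $t$ and letting $t\to0$ yields (NS).

(ii) Put $g(\I)=\mu(Z(\I)\ge1)$. We claim that there is an integer $c_0\ge2$ with the following property. If $\I\subset[1,N]$ is an interval with $\#\I\ge|\log r|$, and $\I'\subset[1,N]$ is any set at distance at least $c_0\#\I$ from $\I$, then
\begin{equation}\label{lac}
\int_{\{Z(\I)\ge1\}}Z(\I')\dd\mu\ge g(\I)\min(1,\Lambda(\I'))-2e_r-r.
\end{equation}
Indeed, let $i=\min\I$. The function $\max_{n\in\I}\phi^-_{R^ny}\circ T^{n-i}_{R^iy}$ has Lipschitz norm $O(r^{-3}e^{\chi\#\I})$ and integral at least $g(\I)-e_r$. Apply (EM) to it and to each $\phi^-_{R^ny}$ with $n\in\I'$. For large $c_0$ each error is at most $r^{\bd+2}$, and summing gives \eqref{lac}.

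(iii) Let $h=t/n_0$ with $n_0\in\mathbb N$, and let $M=\lfloor h/m_r\rfloor$. Put $\I_k=(kM,(k+1)M]$ for $0\le k<n_0$. Under $\PP$, the variables $Z(\I_k)$ converge in law to independent Poisson variables of mean $h$. Their means converge too, so they are uniformly integrable. In particular
\[
u(y)=\int_{\{Z(\I_0)\ge2\}}Z(\I_0)\dd\mu\qquad\text{satisfies}\qquad\lim_{r\to0}\int u\dd\nu\le h^2 .
\]

Fix $\beta\in(0,1)$, put $\beta'=\beta/(20c_0)$, and suppose that $\Lambda(\I_0)\ge\beta$. Let $\I\subset\I_0$ be a shortest interval with $\Lambda(\I)\ge\beta'$. Since $p_n=O(r^d)$, we have $\#\I\ge|\log r|$. The points of $\I_0$ at distance less than $c_0\#\I$ from $\I$ can be split into at most $10c_0$ intervals shorter than $\I$. So the remaining set $\I'\subset\I_0$ has $\Lambda(\I')\ge\beta/2$.

Now $g(\I)\ge\beta'-u$, and the left side of \eqref{lac} is at most $u$. Hence $2u+2e_r+r\ge\beta\beta'/2$. By Markov's inequality, $\limsup\nu(\Lambda(\I_0)\ge\beta)\le C_\beta h^2$. Since $g\le\min(1,\Lambda)$, stationarity gives
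\[
\limsup_{r\to0}\int g(\I_k)^2\dd\nu\le\beta h+C_\beta h^2\qquad\text{for all }k.
\]

(iv) If $|k-l|>c_0$, then \eqref{lac} and uniform integrability give
\[
\limsup_{r\to0}\int g(\I_k)g(\I_l)\dd\nu\le h^2.
\]
So $G=\sum_kg(\I_k)$ satisfies
\[
\limsup_{r\to0}\int G^2\dd\nu\le t^2+(2c_0+1)t(\beta+C_\beta h),\qquad\lim_{r\to0}\int G\dd\nu\ge t-th.
\]
Moreover $G\le\Lambda([1,N])$, and the mean of $\Lambda([1,N])$ tends to $t$. Letting $h\to0$ and then $\beta\to0$, we find that $\Lambda([1,N])\to t$ in $L^1$. This is (LLN).\qed

\subsection{Short returns}

We show that (NS) holds almost everywhere, using the density theorem as in \cite{PS}. Cover $X$ by $O(n^{2d})$ balls of radius $n^{-2}$ and apply (EM) to each of them. This gives
\[
\mu\bigl(\dist(T_y^nx,x)<n^{-2}\bigr)\le Cn^{-2d}+Cn^{2d+4}e^{-\gamma n},
\]
which is summable. By the Borel--Cantelli lemma, a.e.\ $z\in X\times Y$ satisfies $\dist(S^nz,z)\ge n^{-2}$ for large $n$. Such a point is not periodic, so there is $c(z)>0$ with $\dist(S^nz,z)\ge c(z)n^{-2}$ for all $n\ge1$.

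Almost every point is a density point of one of the sets $\{c(z)\ge1/j\}$. At such a centre, $\varphi_{Q_r}\ge(2jr)^{-1/2}$ on a proportion $1-o(1)$ of $Q_r$. This completes the proof of Theorem \ref{main}.\qed

\subsection{Proof of Proposition \ref{mem}}

We use factorial moments, as in \cite{A,DFL}. Let $\I=\{n\;|\;nm_r\in I\}$ and $Z=Z(\I)$, and fix $q\ge1$. Apply (MEM) to $\phi^\pm$. There is $K$ such that, for $j\le q+1$ and times $n_1<\dots<n_j$ with gaps larger than $K|\log r|$,
\[
\prod_ip^-_{n_i}-r^{(q+2)\bd}\le\mu\Bigl(\bigcap_iH_{n_i}\Bigr)\le\prod_ip^+_{n_i}+r^{(q+2)\bd}.
\]
Let $U_j(x)$ count the tuples of this kind in $\I$ with $x\in\bigcap H_{n_i}$. Since $p_n=O(r^d)$, the tuples with a shorter gap contribute $o(1)$ to $\Lambda(\I)^j$. So (LLN) gives
\[
\int U_j\dd\mu=\frac{|I|^j}{j!}+o(1).
\]
By (LR) there is a constant $b$ such that taking every $b$th visit leaves gaps larger than $K|\log r|$. Hence $\binom{\lfloor Z/b\rfloor}{q+1}\le U_{q+1}$, and $\int Z^{q+1}\dd\mu$ is bounded in probability.

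By (NS), $\mu\bigl(U_q\neq\binom Zq\bigr)=o(1)$. H\"older's inequality now gives $\int\binom Zq\dd\mu=|I|^q/q!+o(1)$. This holds for every $q$, so the Bonferroni inequalities give $\mu(Z=0)=e^{-|I|}+o(1)$. Integrating over $y$ proves \eqref{kall}.\qed

\section{The law of large numbers in the base}

Write $\mathcal E_Nf=\frac1N\sum_{n=1}^Nf\circ R^n-\int f\dd\nu$. Condition (LLN) says that $\|\mathcal E_Nf_r\|_1=o(m_r)$ for $N=\lfloor t/m_r\rfloor$.

\subsection{Proof of Theorem \ref{dim}}\label{bumps}

We may assume $d'\ge1$, and we work in a relatively compact coordinate patch.

(i) Let $(\psi_{j,i})_i$ be a partition of unity by translates of a fixed bump function, rescaled to size $2^{-j}$. Put $N_j=\lceil2^{j(\bd-\eps)}\rceil$ for a small $\eps>0$. Every sum $\sum_i\pm\psi_{j,i}$ has $C^s$ norm $O(2^{js})$. Squaring (EE) and averaging over the signs gives
\[
\sum_i\|\mathcal E_{N_j}\psi_{j,i}\|_2^2\le C2^{2js}N_j^{-2(1-\delta)}.
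\]
Call $\psi_{j,i}$ \emph{bad} if $\|\mathcal E_{N_j}\psi_{j,i}\|_2>\frac1j\int\psi_{j,i}\dd\nu$. These integrals are of order $2^{-jd'}$. So the number of bad functions at scale $j$ is at most
\[
Cj^2\,2^{2j(s+d'-(1-\delta)(\bd-\eps))}.
\]
Take $\eps$ small. In case (i) there are then no bad functions for large $j$. In case (ii) their number is $O(2^{j(d'-\eps')})$ for some $\eps'>0$. By the Borel--Cantelli lemma, for a.e.\ $y^*$ and all large $j$, none of their supports comes within distance $j^22^{-j}$ of $y^*$.

(ii) Given $r$, choose $j$ with $r\asymp j2^{-j}$. Let $y_i$ be the centres of the bumps, and put $g=\sum_if_r(y_i)\psi_{j,i}$. For small $r$, no bad function occurs in this sum.

The functions $v\mapsto r^{-d}f_r(y^*+rv)$ converge uniformly to a multiple of $(1-|v|^2)_+^{d/2}$, where $|\cdot|$ is the Riemannian norm at $y^*$. Since $2^{-j}=o(r)$, it follows that $\|f_r-g\|_1=o(m_r)$. Also $N_j=o(N)$. Splitting $[1,N]$ into blocks of length $N_j$ gives
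\[
\|\mathcal E_Nf_r\|_1\le2\|f_r-g\|_1+\Bigl(\frac1j+\frac{2N_j}N\Bigr)\int g\dd\nu=o(m_r).\qquad\qed
\]

\subsection{Proof of Theorem \ref{sharp}}

The idea is to confine orbits, for a long time, to a set that smooth functions can hardly detect.

(i) \emph{Digits.} Record the binary digits of the coordinates of $y\in\T^{d'}$ as independent signs. The $j$th digits of the $d'$ coordinates form \emph{level} $j$, and we order the digits by level.

Fix an integer $p>s$. Let $w_j$ be the product of the digits of the first coordinate at levels $j+1,\dots,j+p$. Integrating against $w_j$ over a dyadic cube $\Delta$ of side $2^{-j}$ takes $p$ successive differences, so it annihilates polynomials of degree less than $p$. By Taylor's formula,
\begin{equation}\label{moments}
\Bigl|\int_\Delta fw_j\dd\nu\Bigr|\le C2^{-j(s+d')}\|f\|_{C^s}.
\end{equation}

We choose a rapidly increasing sequence $(j_k)$. In case (i), let $\mathcal D_k$ consist of the dyadic cube of side $2^{-j_k}$ containing $y^*=(\frac13,\dots,\frac13)$. In case (ii), let it consist of all dyadic cubes of this side. Put $n_k=j_k\bd$, $n_k'=n_k+\#\mathcal D_k$ and $n_0'=0$. In both cases the hypothesis says that
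\begin{equation}\label{hyp}
(\#\mathcal D_k)^{1/2}\,2^{-j_k(s+d')}\le2^{-n_k(1-\delta)}.
\end{equation}
Take $l_k\ge j_k+p$ with $l_k\min(s,1)\ge n'_k$. Choose $j_{k+1}$ so large that $n_{k+1}>n'_k$ and that the levels in $(l_k,j_{k+1}]$ contain a block $\mathcal B_k$ of $n'_k-n'_{k-1}$ digit positions. Reserve one position in $\mathcal B_k$ for each $\Delta\in\mathcal D_k$.

(ii) \emph{The map.} We recode $y$ as follows. Whenever $y\in\Delta\in\mathcal D_k$, interchange the value of $w_{j_k}$ with the digit reserved for $\Delta$. The value of $w_{j_k}$ is changed through its last factor. On the levels in $(j_k,j_{k+1}]$ this is a permutation of words that depends only on the earlier digits. So the recoding is a measure-preserving bijection, and the new digits on these levels are independent of the old digits up to level $j_k$.

Let $v_\Delta$ be the new digit reserved for $\Delta$. Then
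\begin{equation}\label{trap}
v_\Delta=w_{j_k}\quad\text{on }\Delta\in\mathcal D_k.
\end{equation}
Let $\zeta_1,\zeta_2,\dots$ be the new digits outside the blocks, in their order. Let $\xi_n$, for $n'_{k-1}<n\le n_k$, be the unreserved new digits of $\mathcal B_k$. Let $\xi_n$, for $n_k<n\le n'_k$, be the products $\xi_{n_k}v_\Delta$ with $\Delta\in\mathcal D_k$.

The $\zeta_i$ and $\xi_n$ are independent signs that determine $y$. We let $R$ act as the shift on $\zeta$ and as the dyadic adding machine on $\xi$, with $\xi_1$ as the fastest digit.

(iii) \emph{Ergodic sums, the fast part.} Let $\int f\dd\nu=0$ and $\|f\|_{C^s}=1$. We have $f-\EE(f|\xi)=\sum_{i\ge1}\tilde f_i$, where
\[
\tilde f_i=\EE(f|\zeta_1,\dots,\zeta_i,\xi)-\EE(f|\zeta_1,\dots,\zeta_{i-1},\xi).
\]
By \eqref{trap} and induction, $\zeta_1,\dots,\zeta_i$ and $\xi$ determine the first $i$ old digits. So $\|\tilde f_i\|_2$ decays exponentially in $i$. For fixed $i$ the functions $\tilde f_i\circ R^n$ are orthogonal. Hence the ergodic sums of $f-\EE(f|\xi)$ are $O(N^{1/2})$ in $L^2$.

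(iv) \emph{Ergodic sums, the slow part.} Put $g_n=\EE(f|\xi_{n+1},\xi_{n+2},\dots)$. We claim that
\begin{equation}\label{slow}
\|g_n\|_2\le C2^{-n(1-\delta)}.
\end{equation}
Let $n'_{k-1}\le n<n'_k$. Replace $f$ by its conditional expectation $\bar f$ given the old digits up to level $l_k$. This costs $O(2^{-n_k'})$. Given these digits, the new digits in $\mathcal B_k,\mathcal B_{k+1},\dots$ have density $1+\sum_{\Delta\in\mathcal D_k}1_\Delta w_{j_k}v_\Delta$ with respect to the uniform distribution. Therefore
\[
\EE(\bar f\,|\,\xi_i,\ i>n'_{k-1})=\sum_{\Delta\in\mathcal D_k}v_\Delta\int_\Delta fw_{j_k}\dd\nu .
\]
By \eqref{moments} and \eqref{hyp}, this has $L^2$ norm $O(2^{-n_k(1-\delta)})$, which gives \eqref{slow} for $n<n_k$. For $n\ge n_k$, averaging over $\xi_{n_k}$ annihilates every $v_\Delta$, and \eqref{slow} follows again.

The function $g_{n-1}-g_n$ sums to zero over each full cycle of the first $n$ digits of the adding machine. So its ergodic sums have $L^2$ norm at most $2\min(N,2^n)\|g_{n-1}-g_n\|_2$. The ergodic sums of $g_0=\EE(f|\xi)$ are therefore bounded in $L^2$ by
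\[
C\sum_n\min(N,2^n)\,2^{-n(1-\delta)}\le CN^\delta .
\]
Since $\delta\ge\frac12$, this proves (EE). In particular $R$ is ergodic.

(v) \emph{Failure of (LLN).} Let $r=2^{-j_k-p-2}$, and suppose that $B_r(y^*)$ lies in a dyadic cube of side $2^{-j_k-p}$. In case (i) this is true for all $k$. In case (ii) it is true for a.e.\ $y^*$ and infinitely many $k$, by the second Borel--Cantelli lemma.

By \eqref{trap}, $v_\Delta=w_{j_k}(y^*)$ on this ball, where $y^*\in\Delta\in\mathcal D_k$. With probability $\frac14$, a point has the opposite value of $v_\Delta$ and has its counter digit $\xi_{n_k-1}$ in the state zero. For such a point $v_\Delta$ does not change during $2^{n_k-2}$ steps, so its orbit avoids $B_r(y^*)$ for that long.

Now $2^{n_k}\asymp1/m_r$. Hence there is a fixed $t>0$ for which the sum in (LLN) vanishes with probability at least $\frac14$ along these radii. The last assertion follows from Theorem \ref{main}.\qed

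\section{Verification of the examples}\label{exproofs}

\subsection{Translations}

Assume \eqref{dioph}. Taking $k=(n,0,\dots,0)$ shows that returns to $B_r(y^*)$ take time at least $cr^{-1/\bd}$. So (NS) holds everywhere.

Up to an error $o(1)$ in $L^1$, the function $f_r/m_r$ equals $r^{-d'}F((y-y^*)/r)$, where $F$ is a multiple of $(1-|v|^2)_+^{d/2}$. Ergodic averages contract $L^1$. To prove (LLN) we may therefore replace $F$ by an $L^1$-close function whose Fourier transform is supported in a ball, say of radius $A$, and periodise. The result $g$ satisfies
\[
\|\mathcal E_Ng\|_2^2\le C\sum_{0<|k|\le A/r}(N\|k\cdot\omega\|_\T)^{-2}.
\]
The points $k\cdot\omega$ with $|k|\le A/r$ are $\varrho$-separated modulo $1$, where $\varrho=\min_{0<|k|\le2A/r}\|k\cdot\omega\|_\T$. So the sum is $O((N\varrho)^{-2})$. For $N\asymp r^{-\bd}$, condition \eqref{dioph} gives $N\varrho\to\infty$. This proves (LLN).

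Conversely, suppose that $\|k\cdot\omega\|_\T\le C|k|^{-\bd}$ for infinitely many $k$. Put $r=1/(20|k|)$. The $k$th Fourier coefficient of $f_r$ then has modulus at least $m_r/2$. For a small fixed $t$ and $N=\lfloor t/m_r\rfloor$ we have $N\|k\cdot\omega\|_\T\le\frac1{20}$. So the $k$th coefficient of $\mathcal E_Nf_r$ has modulus at least $m_r/4$, and (LLN) fails at every point. Example \ref{rot} now follows from Theorem \ref{main}.

\subsection{Horocycle maps}

Here $d'=3$. The map $R$ has no fixed point, so $\dist(Ry,y)\ge c$ by compactness. Conjugating by the geodesic flow gives $\dist(R^ny,y)\ge c'/n$. Hence (NS) holds everywhere.

The assumption on the Laplacian means that the representation of $PSL_2(\R)$ on the functions of mean zero is tempered. By \cite{CHH}, any two eigenvectors $u,v$ of the rotation subgroup in this space satisfy
\[
|\langle u\circ R^n,v\rangle|\le C\,\frac{\log(2+n)}{1+n}\,\|u\|_2\|v\|_2 .
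\]
Let $\psi=\psi_{j,i}$ be as in \S\ref{bumps}, and decompose $\psi-\int\psi\dd\nu=\sum_ku_k$ into such eigenvectors, with $u_k$ of weight $k$. Then $\sum\|u_k\|_2^2=O(2^{-3j})$ and $\sum k^2\|u_k\|_2^2=O(2^{-j})$. The Cauchy--Schwarz inequality gives $\sum\|u_k\|_2=O(2^{-j})$. Hence
\[
\|\mathcal E_N\psi\|_2\le C\,2^{-j}N^{-1/2}\log N .
\]
For $N=N_j$ and $\bd\ge5$ this is $o(2^{-3j}/j)$. So there are no bad functions for large $j$, and step (ii) of \S\ref{bumps} gives (LLN) everywhere. Example \ref{horo} follows from Theorem \ref{main}.

\end{document}
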